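# Super-Universal Newton Method for Monotone Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Newton-type methods for composite monotone inclusions, which include convex–concave saddle-point problems and monotone variational inequalities. We prove that the second derivative of a monotone operator is controlled by the symmetric part of its Jacobian and by its own modulus of continuity. As a result, it never has to be computed. If the second derivative is Lipschitz continuous, our method reaches residual $\varepsilon$ in $\tilde O(\varepsilon^{-1/4})$ Newton steps. To our knowledge, this bound was available only to third-order tensor methods, and the best bound for Newton-type methods was $\tilde O(\varepsilon^{-2/5})$. More generally, for every degree of smoothness $q\in[2,4]$ the method needs $\tilde O(\varepsilon^{-2/(3q-4)})$ steps, without knowing the problem class. The main term is optimal up to a doubly logarithmic factor, even among deterministic methods that use derivatives of all orders. Under an unknown error bound, the method accelerates automatically.

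**Keywords:** Newton method, monotone operators, saddle-point problems, variational inequalities, global complexity bounds, universal methods

## 1 Introduction

**Motivation.** Saddle-point problems, equilibrium models and variational inequalities all ask for a zero of a monotone operator $V$. First-order methods solve them at the rate $O(1/k)$ [17]. One expects more from Newton's method. However, there is no objective function to guide it, and its global theory has developed more slowly than in minimization.

Monteiro and Svaiter [16] combined Newton steps with an extragradient correction. They obtained the complexity $\tilde O(\varepsilon^{-2/3})$ for operators with Lipschitz continuous Jacobian. Methods of order $p$, which use the derivatives of $V$ up to order $p-1$, were then shown to need $\tilde O(\varepsilon^{-2/(p+1)})$ iterations [1, 3, 14].

These exponents were recently improved. For convex–concave problems, Chen et al. [7] proved an upper bound with exponent $4/(3p+1)$ and a lower bound with exponent $2/(3p-1)$. The latter was attained for monotone variational inequalities, up to logarithms, in [15], and the lower bound was extended to general randomized methods in [13]. In these results the order of the method is tied to the smoothness of the problem. The Jacobian gives $\varepsilon^{-2/5}$, while $\varepsilon^{-1/4}$ requires the tensor $\nabla^2V$.

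In convex minimization this tie has been broken. Nesterov observed that the third derivative of a convex function is bounded through the second and the fourth [18]. This led to second-order methods with third-order rates [12, 19]. Doikov, Mishchenko and Nesterov [9] showed that one regularized Newton method adapts to all functions with Hölder continuous second or third derivative, and to an unknown degree of uniform convexity. They called it *super-universal* and asked for accelerated schemes of the same kind.

These arguments use the fact that convexity constrains the whole Hessian. Monotonicity constrains only the symmetric part of the Jacobian. The skew-symmetric part, which carries the interaction between the players in a game, is free. Indeed, the key inequality of [9] is false for monotone operators (Example 1).

In this paper, we show that Newton's method is nevertheless as fast as third-order methods on all monotone problems. Let $M_q$ be the smoothness constant of degree $q$, and let $D$ be the initial distance to the solution set. Up to an additive logarithm and a doubly logarithmic factor, the number of Newton steps is

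$$\boxed{\ \inf_{2\le q\le4}\Big(\frac{M_qD^{q-1}}{\varepsilon}\Big)^{\frac{2}{3q-4}}\ }$$

Here $q=3$ corresponds to a Lipschitz continuous Jacobian, and $q=4$ to a Lipschitz continuous second derivative.

### 1.1 Contributions

**Table 1.** Dependence on $\varepsilon$, without logarithms. Accuracy is measured as in the cited works.

| Method | Problems | Derivatives used | Lipschitz $\nabla V$ | Lipschitz $\nabla^2V$ |
|---|---|---|---|---|
| Super-Universal Newton [9] | minimization | $\nabla V$ | $\varepsilon^{-1/2}$ | $\varepsilon^{-1/3}$ |
| Newton extragradient [16] | monotone | $\nabla V$ | $\varepsilon^{-2/3}$ | – |
| Order $p=2$ [15] | monotone | $\nabla V$ | $\varepsilon^{-2/5}$ | – |
| Order $p=3$ [15] | monotone | $\nabla V,\ \nabla^2V$ | – | $\varepsilon^{-1/4}$ |
| **Algorithm 3** | monotone | $\nabla V$ | $\varepsilon^{-2/5}$ | $\varepsilon^{-1/4}$ |

In Section 2, we define the problem classes and bound the second derivative of a monotone operator.

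Section 3 contains the central result. On a ball whose radius is determined by $M_q$ alone, Newton's method solves the regularized problem in a doubly logarithmic number of steps, however large $\nabla V$ and $\nabla^2V$ are.

In Section 4, we accelerate this local process. In Section 5, we remove all knowledge of the problem class and prove the main complexity bound (Theorem 3). Section 6 gives faster rates for the same method under an error bound. Section 7 gives a matching lower bound for every $q\in[2,4]$.

For integer $q$, the exponent $2/(3q-4)$ is due to [7, 15]. What is new is that, for $q>3$, it is attained with Jacobians only, and by a single method for all $q$.

### 1.2 Notation

We work in $\mathbb R^n$ with the standard Euclidean norm. Any other Euclidean norm reduces to it by a change of variables. Matrices and bilinear maps carry the induced norms. For $P\succeq0$ we write $\|h\|_P=\langle Ph,h\rangle^{1/2}$. The projection onto a closed convex set $Q$ is $\Pi_Q$. The constants hidden in $O(\cdot)$ are absolute.

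### 1.3 Overview of the Main Ideas

**Removing second derivatives.** Let $S$ be the symmetric part of $\nabla V$. Since $S\succeq0$ everywhere, $S$ cannot change quickly where it is small. The skew-symmetric part has no sign, but its derivative is a linear combination of derivatives of $S$. This identity is classical in elasticity, where it underlies Korn's inequality [8]. It transfers the bound from $S$ to the whole tensor $\nabla^2V$.

**Two regimes of Newton's method.** The resulting bound holds only in a local norm, and the Euclidean error of a Newton step can be huge. We therefore confine the iterates to a ball. The normalized length $E$ of a step in the local norm then obeys two recurrences:

$$E_+\le\max\{1,\sqrt E\}\qquad\text{and}\qquad E_+\le E^2/10 .$$

The first brings the process to the region of quadratic convergence, and the second finishes it.

**Acceleration.** The residuals $g_{k+1}=\lambda(x_k-x_{k+1})$ of the proximal-point method satisfy the classical inequality $\|g_{k+1}-g_k\|^2\le\|g_k\|^2-\|g_{k+1}\|^2$ (see [2]). So over $N$ iterations, the explicit step $x_k-g_k/\lambda$ predicts $x_{k+1}$ with typical error $\tau=\|g_0\|/(\lambda\sqrt N)$.

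With a suitable regularization, $N\approx\lambda D/\|g_0\|$ iterations halve the residual. Hence $\tau\approx D/N^{3/2}$. Newton's method can correct the prediction if $\lambda\gtrsim M_q\tau^{q-2}$, and this gives the exponent $2/(3q-4)$.

Acceleration from a ball oracle goes back to [6]. When a prediction is poor we damp the step, an idea used for minimization in [5].

## 2 Problem Classes

Consider the problem

$$\text{find }x^*\text{ such that}\quad 0\in G(x^*),\qquad G:=V+\partial\psi. \tag{1}$$

Here $\psi$ is a simple proper closed convex function, and $Q$ is the closure of its domain. The operator $V:\mathbb R^n\to\mathbb R^n$ is continuously differentiable and monotone on the whole space:

$$S(x):=\tfrac12\big(\nabla V(x)+\nabla V(x)^\top\big)\succeq0,\qquad x\in\mathbb R^n .$$

We assume that the solution set $X^*$ is nonempty. A *pair* of $G$ is a couple $(x,v)$ with $v\in G(x)$. Our goal is a pair with $\|v\|\le\varepsilon$.

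Following [9], we measure smoothness by

$$M_q:=\sup_{x\ne y}\frac{\|\nabla V(x)-\nabla V(y)\|}{\|x-y\|^{q-2}},\qquad 2\le q\le3, \tag{2}$$

$$M_q:=\sup_{x\ne y}\frac{\|\nabla^2V(x)-\nabla^2V(y)\|}{\|x-y\|^{q-3}},\qquad 3\le q\le4. \tag{3}$$

In (3), $V$ must be twice continuously differentiable. For $q=3$ either definition may be used. Adding an affine map to $V$ does not change these constants.

**Assumption 1.** $M_q<\infty$ for some $q\in[2,4]$.

In the rest of this section we are in case (3). Denote by $S'(x)[w]$ the derivative of $S$ at $x$ along $w$.

**Lemma 1.** *For all $x,h,v$,*

$$\langle\nabla^2V(x)[h,h],v\rangle=2\langle S'(x)[h]\,h,v\rangle-\langle S'(x)[v]\,h,h\rangle. \tag{4}$$

**Proof.** By the definition of $S$,

$$2\langle S'(x)[h]h,v\rangle=\langle\nabla^2V(x)[h,h],v\rangle+\langle\nabla^2V(x)[h,v],h\rangle,$$

$$\langle S'(x)[v]h,h\rangle=\langle\nabla^2V(x)[v,h],h\rangle .$$

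Subtract, using $\nabla^2V(x)[h,v]=\nabla^2V(x)[v,h]$. ∎

**Lemma 2.** *Let $t>0$ and $P=\frac1t\big(S(x)+M_qt^{q-2}I\big)$. Then, for all $w,h,v$,*

$$-\|w\|P\preceq S'(x)[w]\preceq\|w\|P, \tag{5}$$

$$|\langle\nabla^2V(x)[h,h],v\rangle|\le2\|h\|\,\|h\|_P\|v\|_P+\|v\|\,\|h\|_P^2. \tag{6}$$

**Proof.** The first step is the argument of [18]. For $\|w\|=1$, monotonicity and (3) give

$$0\preceq S(x\pm tw)\preceq S(x)\pm tS'(x)[w]+\tfrac{M_q}{q-2}t^{q-2}I .$$

Since $q-2\ge1$, this proves (5). Consequently, $|\langle S'(x)[w]h,v\rangle|\le\|w\|\,\|h\|_P\|v\|_P$. Apply this bound to both terms in (4). ∎

When $V$ is a gradient, Lemma 4 in [9] bounds the Euclidean norm of $\nabla^2V(x)[h,h]$ through $\langle S(x)h,h\rangle$, $\|h\|$ and $M_q$. For monotone operators no such bound exists.

**Example 1.** For $a>0$, let $V(x)=\big(\tfrac13x_1^3,\ a^2x_2+ax_1^2\big)$ on $\mathbb R^2$. Then $S(x)=(x_1,a)^\top(x_1,a)\succeq0$ and $M_4=2$. For $h=(1,0)$ we have $\langle S(0)h,h\rangle=0$, while $\nabla^2V(0)[h,h]=(0,2a)$ is arbitrarily large.

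## 3 Newton Method on a Ball

Fix a center $u\in Q$, a vector $b$, and $\lambda,\tau>0$. A *Newton step* from $z$ is the step of Josephy [11] for the regularized problem on a ball. It finds a point $z_+$, a subgradient $\psi'\in\partial\psi(z_+)$ and a number $\nu\ge\lambda$ such that

$$\begin{gathered}V(z)+\nabla V(z)(z_+-z)+\psi'+\nu(z_+-u)=b,\\ \|z_+-u\|\le\tau,\qquad(\nu-\lambda)\big(\tau-\|z_+-u\|\big)=0.\end{gathered} \tag{7}$$

This step is well defined. The vector $(\nu-\lambda)(z_+-u)$ is a normal to the ball, so (7) asks for a zero of the sum of a strongly monotone affine map, $\partial\psi$, and the normal cone. The domain of $\partial\psi$ meets the interior of the ball. Hence the sum is maximal monotone [20], and it has a unique zero.

For $\psi\equiv0$, the step is

$$z_+=u+\big(\nabla V(z)+\nu I\big)^{-1}\big(b-V(z)+\nabla V(z)(z-u)\big),$$

where $\nu\ge\lambda$ is the smallest value that puts $z_+$ in the ball. As in a trust-region method, this takes one matrix factorization and a univariate search.

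> **Algorithm 1: Newton Method on a Ball**
>
> **Input:** $u\in Q$, $b$, $\lambda$, $\tau$.
>
> 1. Set $z_0=u$, $A=1+\|\nabla V(u)\|/\lambda$, and $m=\lceil\log_2\log_2(2A)\rceil$.
> 2. For $i=0,\dots,2m$:
>    - Compute $(z_{i+1},\psi'_{i+1},\nu_{i+1})$ by step (7) from $z_i$.
>    - Set $h_i=z_{i+1}-z_i$ and $\delta_i=V(z_{i+1})-V(z_i)-\nabla V(z_i)h_i$.
>    - If $\|\delta_i\|\le\frac12\lambda\tau$, return $(z,w,\nu)=(z_{i+1},\,V(z_{i+1})+\psi'_{i+1},\,\nu_{i+1})$.
> 3. Report failure.

For any values of the parameters, a returned triple satisfies

$$w\in G(z),\qquad\|w-b+\nu(z-u)\|\le\tfrac12\lambda\tau,\qquad\text{and either }\nu=\lambda\text{ or }\|z-u\|=\tau. \tag{8}$$

**Theorem 1.** *Suppose that, for some $q\in[2,4]$,*

$$1600\,M_q\tau^{q-2}\le\lambda. \tag{9}$$

*Then Algorithm 1 does not fail.*

**Proof.** In case (2), $\|\delta_0\|\le M_q\tau^{q-1}\le\frac12\lambda\tau$, so the first step is accepted.

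Consider case (3). Replace $V(x)$ by $V(u+\tau x)/(\lambda\tau)$, and rescale $\psi$ and $b$ accordingly. This leaves $A$ unchanged. We may thus assume that $u=0$, $\lambda=\tau=1$, and $M_q\le c^2$ with $c=\frac1{40}$. Suppose that the method has not stopped before $i=2m$. We show that it stops there.

*Linearization error.* Write $S=S(0)$. For $\theta\ge1$, define

$$|h|_\theta^2:=\tfrac1\theta\langle Sh,h\rangle+\theta\|h\|^2\ \ge\ \|h\|^2,\qquad E_i:=|h_i|_1 .$$

Apply Lemma 2 at the origin with $t=\theta/c\ge1$. Since $M_qt^{q-2}\le c^2t^2=\theta^2$, we have $P\preceq c\big(\frac1\theta S+\theta I\big)$.

All iterates lie in the unit ball, on which $\|\nabla^2V(z)-\nabla^2V(0)\|\le c^2$. By Taylor's formula,

$$\big\|\delta_i-\tfrac12\nabla^2V(0)[h_i,h_i]\big\|\le\tfrac12c^2\|h_i\|^2 .$$

Together with (6), this gives, for all $v$ and all $\theta\ge1$,

$$|\langle\delta_i,v\rangle|\le c\,\big(\|h_i\|\,|h_i|_\theta\,|v|_\theta+\|v\|\,|h_i|_\theta^2\big). \tag{10}$$

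*Two consecutive steps.* For $\|z\|\le1$, inequality (5) with $\theta=1$ yields

$$S(z)+I\succeq S+I+S'(0)[z]-c^2I\succeq(1-c-c^2)(S+I)\succeq\tfrac12(S+I). \tag{11}$$

For $i\ge1$, put $\zeta_i=\psi'_i+(\nu_i-1)z_i$. This is a subgradient at $z_i$ of the sum of $\psi$ and the indicator of the ball. Equation (7) for steps $i$ and $i+1$ reads

$$V(z_{i+1})-\delta_i+\zeta_{i+1}+z_{i+1}=b,\qquad V(z_{i+1})+\nabla V(z_{i+1})h_{i+1}+\zeta_{i+2}+z_{i+2}=b .$$

Subtract the first equation from the second and multiply by $h_{i+1}$. Since $\langle\zeta_{i+2}-\zeta_{i+1},h_{i+1}\rangle\ge0$, inequality (11) gives

$$\tfrac12E_{i+1}^2\le|\langle\delta_i,h_{i+1}\rangle|. \tag{12}$$

*Two recurrences.* First, combine (12) with (10) for $\theta=1$. We get $\frac12E_{i+1}^2\le2cE_i^2E_{i+1}$, that is,

$$E_{i+1}\le E_i^2/10. \tag{13}$$

Second, suppose that $\theta:=\max\{E_i,E_{i+1}\}\ge1$. Both steps have Euclidean length at most $2$. Hence $|h_i|_\theta^2$ and $|h_{i+1}|_\theta^2$ are at most $\theta+4\theta=5\theta$. Now (10) and (12) give

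$$E_{i+1}^2\le40c\,\theta=\max\{E_i,E_{i+1}\}.$$

Therefore, in all cases,

$$E_{i+1}\le\max\{1,\sqrt{E_i}\}. \tag{14}$$

*Termination.* We have $E_0\le\sqrt A$ and $1\le A\le2^{2^m}$. By (14), $E_m\le\sqrt2$. By (13), it follows that $E_{2m}\le10\,(\sqrt2/10)^{2^m}$.

A unit vector $v$ has $|v|_1\le\sqrt A$. So (10) with $\theta=1$ implies

$$\|\delta_{2m}\|\le2c\sqrt A\,E_{2m}^2\le5\Big(\frac{\sqrt2}{50}\Big)^{2^m}<\frac12 .\qquad∎$$

## 4 Acceleration

Fix an anchor $y$ and $\mu>0$. Let

$$V_\mu(x):=V(x)+\mu(x-y),\qquad G_\mu:=V_\mu+\partial\psi .$$

The operator $G_\mu$ is maximal and $\mu$-strongly monotone. Denote its zero by $x_\mu$. The following procedure reduces the residual of $G_\mu$ to a given level $\eta$.

> **Algorithm 2: Damped Predictor–Corrector Scheme**
>
> **Input:** a pair $(x_0,g_0)$ of $G_\mu$, a level $\eta>0$, an integer $N\ge1$.
>
> 1. Set $\lambda=N\mu$ and $\tau=\eta/(\lambda\sqrt N)$.
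> 2. For $k=0,1,\dots$:
>    - Set $u_k=\Pi_Q(x_k-g_k/\lambda)$ and $b_k=\lambda(x_k-u_k)$.
>    - Run Algorithm 1 for $V_\mu$ with $(u_k,b_k,\lambda,\tau)$. If it fails, report failure. Otherwise, let $(z_k,w_k,\nu_k)$ be its output.
>    - If $\|w_k\|\le\eta$, return $(z_k,w_k)$.
>    - Set $\gamma_k=\lambda/\nu_k$, $\ x_{k+1}=x_k+\gamma_k(z_k-x_k)$, and $g_{k+1}=b_k+\gamma_k(w_k-b_k)$.

After a damped step, $(x_k,g_k)$ need not be a pair of $G_\mu$. We measure the defect by an enlargement of the operator, as in [4]. Call a triple $(x,g,\xi)$ *admissible* if $x\in Q$, $\xi\ge0$, and

$$\langle g-w',x-z'\rangle\ge\mu\|x-z'\|^2-\xi\qquad\text{for all pairs }(z',w')\text{ of }G_\mu. \tag{15}$$

Its *potential* is $W=\|g\|^2+2\lambda\xi$. The triple $(x_0,g_0,0)$ is admissible.

**Lemma 3.** *Let $(x_k,g_k,\xi_k)$ be admissible, and suppose that iteration $k$ neither fails nor returns. Then $(x_{k+1},g_{k+1},\xi_{k+1})$ is admissible for some $\xi_{k+1}$, and*

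$$W_{k+1}\le W_k-\frac{\eta^2}{4N}. \tag{16}$$

**Proof.** We omit the index $k$.

*Projection.* The vector $b-g$ is normal to $Q$ at $u$. Put $\xi'=\xi+\langle b-g,u-x\rangle\ge\xi$. For $z'\in Q$ we have $\langle b-g,x-z'\rangle\ge\langle b-g,x-u\rangle$. Hence $(x,b,\xi')$ is admissible. Since $\lambda(u-x)=-b$, its potential is

$$W'=\|b\|^2+2\lambda\xi-2\langle b-g,b\rangle=W-\|b-g\|^2\le W .$$

*Averaging.* Let $\rho=\langle w-b,z-x\rangle$. By (15),

$$\xi'+\rho\ge\mu\|z-x\|^2. \tag{17}$$

Since $0<\gamma\le1$, it follows that $\xi'+\gamma\rho\ge0$. Put $\xi_+=(1-\gamma)(\xi'+\gamma\rho)$. For any pair $(z',w')$ of $G_\mu$,

$$\begin{aligned}\langle g_+-w',x_+-z'\rangle&=(1-\gamma)\langle b-w',x-z'\rangle+\gamma\langle w-w',z-z'\rangle-\gamma(1-\gamma)\rho\\&\ge\mu\big[(1-\gamma)\|x-z'\|^2+\gamma\|z-z'\|^2\big]-\xi_+\\&\ge\mu\|x_+-z'\|^2-\xi_+ .\end{aligned}$$

Thus the new triple is admissible.

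*Progress.* Let $d=z-u$ and $\delta=w-b+\nu d$. By (8), $\|\delta\|\le\frac12\lambda\tau$. From $z-x=d-b/\lambda$ we get

$$\langle b,w-b\rangle=\lambda\langle d,w-b\rangle-\lambda\rho .$$

Also, $\gamma(w-b)+\lambda d=\gamma\delta$. Hence

$$\|g_+\|^2=\|b\|^2-2\gamma\lambda\rho+\gamma^2\|\delta\|^2-\lambda^2\|d\|^2 .$$

Adding $2\lambda\xi_+$, we obtain the identity

$$W_+=W'+\gamma^2\|\delta\|^2-\lambda^2\|d\|^2-2\lambda\gamma(\xi'+\gamma\rho). \tag{18}$$

If $\nu>\lambda$, then $\|d\|=\tau$, and (18) gives $W_+\le W-\frac34\lambda^2\tau^2$.

If $\nu=\lambda$, then $\gamma=1$ and $\lambda(z-x)=\delta-w$. The iteration does not return, so $\|w\|>\eta=\sqrt N\lambda\tau$. Hence $\|\delta-w\|\ge\frac12\sqrt N\lambda\tau$. By (17) and (18),

$$W_+\le W+\tfrac14\lambda^2\tau^2-\tfrac2N\|\delta-w\|^2\le W-\tfrac14\lambda^2\tau^2 .$$

It remains to note that $\lambda^2\tau^2=\eta^2/N$. ∎

**Theorem 2.** *Algorithm 2 calls Algorithm 1 at most $1+4N\|g_0\|^2/\eta^2$ times, and all centers satisfy*

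$$\|u_k-x_\mu\|\le\frac{5\|g_0\|}{2\mu}. \tag{19}$$

*It does not fail if, for some $q\in[2,4]$,*

$$N^{\frac{3q-4}2}\ge\frac{1600\,M_q}{\mu}\Big(\frac\eta\mu\Big)^{q-2}. \tag{20}$$

**Proof.** The first claim follows from (16), since $W_0=\|g_0\|^2$ and $W_k\ge0$.

Next, $W_k\le W_0$ and $\lambda\ge\mu$ give $\|g_k\|\le\|g_0\|$ and $\xi_k\le\|g_0\|^2/(2\mu)$. Apply (15) to the pair $(x_\mu,0)$. For $r=\|x_k-x_\mu\|$ we get

$$\mu r^2\le\|g_0\|\,r+\frac{\|g_0\|^2}{2\mu},$$

so $r\le\frac32\|g_0\|/\mu$. Since $x_k\in Q$, we also have $\|u_k-x_k\|\le\|g_k\|/\lambda\le\|g_0\|/\mu$. This proves (19).

Finally, for $\lambda=N\mu$ and $\tau=\eta/(\mu N^{3/2})$, condition (20) is the same as (9). ∎

## 5 Super-Universal Method

The complete method works in stages, each of which halves a bound $\Gamma_j$ on the residual. It searches for two quantities: the integer $N$, and an estimate $R$ of the distance to the solution. The anchor moves by the extragradient rule of Solodov and Svaiter [21].

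> **Algorithm 3: Super-Universal Newton Method for Monotone Operators**
>
> **Input:** a pair $(\bar x_0,v_0)$ of $G$, and $R_0>0$. Set $y_0=\bar x_0$ and $R=R_0$.
>
> For $j=0,1,\dots$, with $\Gamma_j=2^{-j}\|v_0\|$:
>
> 1. Set $\mu=\Gamma_j/R$ and $y=y_j$.
> 2. Run Algorithm 2 from $\big(\bar x_j,\ v_j+\mu(\bar x_j-y_j)\big)$ with $\eta=\Gamma_j/16$ and $N=1,2,4,\dots$, until it returns a pair $(z,w)$. Set $v=w-\mu(z-y_j)\in G(z)$.
> 3. If $\|v\|>\Gamma_j/2$, double $R$ and go to step 1.
> 4. Set $(\bar x_{j+1},v_{j+1})=(z,v)$.
> 5. If $\|z-y_j\|\le R/16$, set $y_{j+1}=y_j$. Otherwise, set $y_{j+1}=y_j-v/\mu$.
> 6. Halve $R$.

We call one execution of steps 1–3 a *trial*. It is *rejected* if it doubles $R$. Let $D=\operatorname{dist}(\bar x_0,X^*)>0$. We assume that

$$R_0\le8D. \tag{21}$$

A small $R_0$ costs only an additive logarithm. If (21) is violated, Theorem 3 holds with $R_0/8$ in place of $D$, by the same proof.

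**Lemma 4.** *In every trial of stage $j$,*

$$\|v_j\|\le\Gamma_j,\qquad\|\bar x_j-y_j\|\le R/8,\qquad\|y_j-x^*\|\le\|\bar x_0-x^*\|\quad\text{for all }x^*\in X^*. \tag{22}$$

*If a trial is rejected, then the doubled value of $R$ is at most $8\min\{D,\operatorname{dist}(\bar x_j,X^*)\}$.*

**Proof.** Relations (22) hold initially, and doubling $R$ preserves them. The first one passes to the next stage by step 3.

Note that $y_j-v/\mu=z-w/\mu$ and $\|w\|/\mu\le R/16$. Hence $\|\bar x_{j+1}-y_{j+1}\|\le R/16$ in both cases of step 5. This is the second relation for the halved $R$.

If the anchor moves, then $\langle v,z-x^*\rangle\ge0$ gives

$$\begin{aligned}\|y_{j+1}-x^*\|^2&\le\|y_j-x^*\|^2-\tfrac2\mu\langle v,y_j-z\rangle+\tfrac1{\mu^2}\|v\|^2\\&=\|y_j-x^*\|^2-\|z-y_j\|^2+\tfrac1{\mu^2}\|w\|^2\ \le\ \|y_j-x^*\|^2 .\end{aligned}$$

This proves (22).

Since $\mu(y_j-x_\mu)\in G(x_\mu)$, monotonicity implies

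$$\|x_\mu-y_j\|^2+\|x_\mu-x^*\|^2\le\|y_j-x^*\|^2. \tag{23}$$

By strong monotonicity, $\|z-x_\mu\|\le\|w\|/\mu$. Therefore,

$$\|v\|\le\|w\|+\mu\|z-y_j\|\le\Gamma_j/8+\mu\operatorname{dist}(y_j,X^*).$$

So in a rejected trial, $D\ge\operatorname{dist}(y_j,X^*)>\frac38R$. By (22), also $\operatorname{dist}(\bar x_j,X^*)>\frac14R$. ∎

In particular, $R\le8D$ throughout. For $0<\varepsilon<\|v_0\|$, put $J=\lceil\log_2(\|v_0\|/\varepsilon)\rceil$, so that $\|v_J\|\le\varepsilon$. Denote

$$\beta=\frac2{3q-4},\qquad\Lambda=\ln\frac{16D\|v_0\|}{R_0\,\varepsilon},\qquad\ell=\ln\ln\Big(16+\frac{LD}\varepsilon\Big),$$

where $L=\max\{\|\nabla V(x)\|:\ \|x-\bar x_0\|\le25D\}$.

**Lemma 5.** *Let $M_q<\infty$. Suppose that $R\le8\omega_j$ in all trials of stage $j$, for some numbers $\omega_j\le D$. Then the number of Newton steps in the first $J$ stages is*

$$O\Big(\ell\cdot\Big[\Lambda+\sum_{j<J}\Big(\frac{M_q\,\omega_j^{q-1}}{\Gamma_j}\Big)^\beta\Big]\Big). \tag{24}$$

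**Proof.** By (22), Algorithm 2 always starts with $\|g_0\|\le\frac98\Gamma_j=18\eta$. So a run with parameter $N$ makes $O(N)$ calls of Algorithm 1.

Condition (20) holds once $N\ge(1600M_qR^{q-1}/\Gamma_j)^\beta$. Since $N$ is doubled and $\beta\le1$, a trial makes

$$O\big(1+(M_qR^{q-1}/\Gamma_j)^\beta\big)$$

calls. Within a stage, $R$ doubles from trial to trial, and $\frac34\le(q-1)\beta\le1$. Hence the second terms of stage $j$ add up to $O\big((M_q\omega_j^{q-1}/\Gamma_j)^\beta\big)$.

Each accepted trial halves $R$, each rejected trial doubles it, and $R\le8D$. So the total number of trials is at most $2J+\log_2(8D/R_0)=O(\Lambda)$.

It remains to bound the length of one call. By (19), $\|u_k-x_\mu\|\le\frac{45}{16}R\le23D$. By (22) and (23), $\|x_\mu-\bar x_0\|\le2D$. Thus $\|\nabla V(u_k)\|\le L$.

For $j<J$ we have $\lambda\ge\mu\ge\varepsilon/(8D)$. Consequently, in Algorithm 1 applied to $V_\mu$,

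$$A\le2+8LD/\varepsilon\qquad\text{and}\qquad2m+1=O(\ell).\qquad∎$$

We can now state the main result.

**Theorem 3.** *Under Assumption 1 and condition (21), Algorithm 3 finds $v\in G(x)$ with $\|v\|\le\varepsilon$ after*

$$\boxed{\ O\Big(\ell\cdot\Big[\inf_{2\le q\le4}\Big(\frac{M_qD^{q-1}}\varepsilon\Big)^{\frac2{3q-4}}+\Lambda\Big]\Big)\ } \tag{25}$$

*Newton steps. Each step uses one Jacobian and at most two values of $V$.*

**Proof.** Apply Lemma 5 with $\omega_j=D$. For $j<J$ we have $\Gamma_j\ge2^{J-1-j}\varepsilon$. Since $\beta\ge\frac14$, it follows that $\sum_{j<J}\Gamma_j^{-\beta}=O(\varepsilon^{-\beta})$. The method does not depend on $q$, so we may take the infimum. ∎

Up to logarithms, the residual after $k$ Newton steps is $M_4D^3/k^4$ for $q=4$, $\ M_3D^2/k^{5/2}$ for $q=3$, and $M_2D/k$ for $q=2$.

**Corollary 1.** *Let $f(x^{(1)},x^{(2)})$ be convex–concave on the whole space, with $M_4$-Lipschitz third derivative. Let $Q=Q_1\times Q_2$ be a compact convex set of diameter $D_Q$. Then Algorithm 3 finds a point of $Q$ with duality gap at most $\varepsilon$ using*

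$$\tilde O\Big(1+\big(M_4D_Q^4/\varepsilon\big)^{1/4}\Big)$$

*gradients and Hessians of $f$.*

**Proof.** Take $V=(\nabla_1f,-\nabla_2f)$, and let $\psi$ be the indicator of $Q$. For a pair $(x,v)$ and any $z\in Q$,

$$f(x^{(1)},z^{(2)})-f(z^{(1)},x^{(2)})\le\langle V(x),x-z\rangle\le\langle v,x-z\rangle\le\|v\|D_Q .$$

Apply Theorem 3 with accuracy $\varepsilon/D_Q$. ∎

## 6 Problems with an Error Bound

We now show that Algorithm 3, unchanged, benefits from growth of the residual away from $X^*$.

**Assumption 2.** For some $s\ge2$ and $\sigma>0$, all pairs $(x,v)$ of $G$ with $\|v\|\le\|v_0\|$ satisfy

$$\sigma\operatorname{dist}(x,X^*)^{s-1}\le\|v\| .$$

This holds if $G$ is uniformly monotone of degree $s$ with constant $\sigma$. It does not require the solution to be unique.

**Theorem 4.** *Let $M_q<\infty$, and let Assumption 2 and condition (21) hold. Then Algorithm 3 reaches residual $\varepsilon$ after $O\big(\ell\,(\Lambda+T)\big)$ Newton steps, where*

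$$T=\begin{cases}\dfrac{q-1}{q-s}\Big(\dfrac{M_qD^{q-s}}\sigma\Big)^\beta,&s<q,\\[3mm]\Big(\dfrac{M_q}\sigma\Big)^\beta\Big\lceil\log_2\dfrac{\|v_0\|}\varepsilon\Big\rceil,&s=q,\\[3mm]\dfrac{s-1}{s-q}\Big(M_q\,\sigma^{-\frac{q-1}{s-1}}\,\varepsilon^{-\frac{s-q}{s-1}}\Big)^\beta,&s>q.\end{cases}$$

**Proof.** Let $\omega_j=\min\{D,(\Gamma_j/\sigma)^{1/(s-1)}\}$. We claim that $R\le8\omega_j$ in stage $j$.

Initially this follows from (21), because Assumption 2 gives $\omega_0=D$. After a rejection it follows from Lemma 4 and Assumption 2. At the end of a stage $R$ is halved, while $\omega_{j+1}\ge\omega_j/2$. This proves the claim, so Lemma 5 applies.

Denote the terms of the sum in (24) by $T_j$. Then

$$T_j\le\Big(M_q\,\sigma^{-\frac{q-1}{s-1}}\,\Gamma_j^{-\frac{s-q}{s-1}}\Big)^\beta .$$

For $s=q$, each term is at most $(M_q/\sigma)^\beta$.

For $s>q$, the bounds form a geometric progression. Use $\Gamma_{J-1}>\varepsilon$ and the inequality $\sum_{i\ge0}2^{-ia}\le1+\frac1{a\ln2}$, valid for $a>0$.

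For $s<q$, put $t_j=\Gamma_j/(\sigma D^{s-1})$. Then

$$T_j=\Big(\frac{M_qD^{q-s}}\sigma\Big)^\beta\min\Big\{t_j^{-\beta},\ t_j^{\beta\frac{q-s}{s-1}}\Big\}.$$

Sum the two geometric progressions, over $t_j\ge1$ and over $t_j<1$. ∎

For example, for a strongly monotone problem with Lipschitz continuous $\nabla^2V$, the main term is $(M_4D^2/\sigma)^{1/4}$.

## 7 Lower Complexity Bound

For integer $q$, lower bounds with our exponent appear in [7, 13]. We give a short proof that covers all $q\in[2,4]$ and uses operators that are monotone on the whole space. The instance is a shift, the usual hard example for fixed-point problems, flattened near the origin. See [10] for higher-order oracles in that setting.

**Theorem 5.** *There is an absolute constant $c_0>0$ with the following property. Let $q\in[2,4]$, $M,D>0$, $k\ge1$ and $n\ge2k+2$. Consider any deterministic method that makes $k$ queries, each returning the value and all derivatives of $V$ at one point. Then there is a monotone $V\in C^\infty(\mathbb R^n;\mathbb R^n)$ with $M_q\le M$, having a zero of norm at most $D$, such that the output $x$ of the method satisfies*

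$$\|V(x)\|\ge c_0\,MD^{q-1}(k+1)^{-\frac{3q-4}2}.$$

**Proof.** Fix $\varphi\in C^\infty(\mathbb R)$ with $\varphi=0$ on $(-\infty,1]$, $\ 0\le\varphi'\le1$, and $\varphi'=1$ on $[2,\infty)$. Then $t-2\le\varphi(t)\le\max\{t,0\}$. For orthonormal vectors $e_1,\dots,e_{k+1}$ and $a=4(k+1)$, define

$$U(x)=x-ae_1-\sum_{i=1}^k\varphi(\langle e_i,x\rangle)\,e_{i+1}.$$

*Properties of $U$.* The sum is a nonexpansive map, so $U$ is monotone. For $p=1,2$,

$$\|\nabla^pU(x)-\nabla^pU(y)\|\le\max_i\big|\varphi^{(p)}(\langle e_i,x\rangle)-\varphi^{(p)}(\langle e_i,y\rangle)\big|\le C\min\{1,\|x-y\|\},$$

with an absolute constant $C$. Hence all constants $M_q$ of $U$ are at most $C$.

The point with coordinates $x^{(1)}=a$ and $x^{(i+1)}=\varphi(x^{(i)})$ along $e_1,\dots,e_{k+1}$ is a zero of $U$. These coordinates lie in $[0,a]$, so its norm is at most $4(k+1)^{3/2}$.

If $\langle e_{k+1},x\rangle=0$, then

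$$\sum_{i=1}^{k+1}\langle e_i,U(x)\rangle=\sum_{i=1}^k\big(\langle e_i,x\rangle-\varphi(\langle e_i,x\rangle)\big)-a\le2k-a\le-2(k+1).$$

Therefore $\|U(x)\|\ge2\sqrt{k+1}$ at every such point.

*Scaling.* Put $r=D/(4(k+1)^{3/2})$ and $V(x)=\frac MC\,r^{q-1}U(x/r)$. This operator has $M_q\le M$ and a zero of norm at most $D$. On the hyperplane $\langle e_{k+1},x\rangle=0$,

$$\|V(x)\|\ge\frac{2M}{4^{q-1}C}\,D^{q-1}(k+1)^{-\frac{3q-4}2}.$$

*Resisting oracle.* Let $x_1,\dots,x_k$ be the queries, and let $x_{k+1}$ be the output. Once $x_i$ is known, choose $e_i$ orthogonal to $x_1,\dots,x_i$ and to $e_1,\dots,e_{i-1}$. This is possible since $n\ge2k+2$.

Near $x_i$, all terms of the sum with index at least $i$ vanish. So the answer at $x_i$ depends only on $e_1,\dots,e_i$, and it is consistent with all later choices. Finally, $\langle e_{k+1},x_{k+1}\rangle=0$. ∎

Thus the main term of (25) is optimal up to the factor $\ell$. For $q\le4$, access to $\nabla^2V$ or to any higher derivative cannot improve the exponent.

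## 8 Discussion

We have shown that the third-order speed and the universality of Newton's method do not depend on the existence of an objective function. Monotonicity is enough. One method, using Jacobians only, has the optimal exponent for every degree of smoothness in $[2,4]$ and adapts to an unknown error bound.

The result has several limitations. Lemma 2 uses monotonicity outside the feasible set, just as its counterpart in [9] uses convexity on the whole space. We solve the subproblem (7) exactly, and it involves a univariate search that the method of [9] avoids. The constants have not been optimized, and we have run no numerical experiments. For $s<q$ we prove linear convergence, but not the superlinear convergence that [9] obtains for minimization. When $V$ is a gradient, specialized accelerated methods remain faster, with complexity $\tilde O(\varepsilon^{-1/5})$ in the functional residual for $q=4$ [12].

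Two questions remain open. The first is whether the factor $\ell$ can be removed for $q>3$. Example 1 suggests that some dependence on the size of the Jacobian may be necessary, but it could be additive. The second is whether Jacobians can exploit smoothness beyond $q=4$. Theorem 5 does not exclude this.

## References

1. D. Adil, B. Bullins, A. Jambulapati, S. Sachdeva. Optimal methods for higher-order smooth monotone variational inequalities. arXiv:2205.06167, 2022.
2. H. Brézis, P.-L. Lions. Produits infinis de résolvantes. *Israel Journal of Mathematics*, 29, 1978.
3. B. Bullins, K. A. Lai. Higher-order methods for convex-concave min-max optimization and monotone variational inequalities. *SIAM Journal on Optimization*, 32, 2022.
4. R. S. Burachik, A. N. Iusem, B. F. Svaiter. Enlargement of monotone operators with applications to variational inequalities. *Set-Valued Analysis*, 5, 1997.
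5. Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. arXiv:2205.15371, 2022.
6. Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford, K. Tian. Acceleration with a ball optimization oracle. *NeurIPS*, 2020.
7. L. Chen, X. Zhang, C. Liu, J. Li, L. Luo, J. Zhang. Solving convex-concave problems with $\tilde O(\epsilon^{-4/(3p+1)})$ $p$th-order oracle complexity. arXiv:2604.19462, 2026.
8. P. G. Ciarlet. *Linear and Nonlinear Functional Analysis with Applications*. SIAM, 2013.
9. N. Doikov, K. Mishchenko, Yu. Nesterov. Super-universal regularized Newton method. arXiv:2208.05888, 2022.
10. U. Jang, E. K. Ryu. Higher-order derivatives do not accelerate the computation of fixed points. arXiv:2607.05947, 2026.
11. N. H. Josephy. Newton's method for generalized equations. Technical report, University of Wisconsin–Madison, 1979.
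12. D. Kamzolov, A. Gasnikov. Near-optimal hyperfast second-order method for convex optimization and its sliding. arXiv:2002.09050, 2020.
13. Y. Li, H. Zhang, C. Zhang, W. Wu, C. Zheng, C. Fang, H. Li, Z. Lin. Near-optimal higher-order oracle complexity for convex–concave minimax optimization. arXiv:2609.28246, 2026.
14. T. Lin, M. I. Jordan. Perseus: a simple and optimal high-order method for variational inequalities. arXiv:2205.03202, 2022.
15. *Matching higher-order oracle complexity for smooth monotone variational inequalities.* Preprint, 2026, as cited in [13].
16. R. D. C. Monteiro, B. F. Svaiter. Iteration-complexity of a Newton proximal extragradient method for monotone variational inequalities and inclusion problems. *SIAM Journal on Optimization*, 22, 2012.
17. A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. *SIAM Journal on Optimization*, 15, 2004.
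18. Yu. Nesterov. Implementable tensor methods in unconstrained convex optimization. *Mathematical Programming*, 186, 2021.
19. Yu. Nesterov. Superfast second-order methods for unconstrained convex optimization. *Journal of Optimization Theory and Applications*, 191, 2021.
20. R. T. Rockafellar. On the maximality of sums of nonlinear monotone operators. *Transactions of the American Mathematical Society*, 149, 1970.
21. M. V. Solodov, B. F. Svaiter. A hybrid approximate extragradient-proximal point algorithm using the enlargement of a maximal monotone operator. *Set-Valued Analysis*, 7, 1999.
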